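\documentclass[12pt, oneside]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[scale=0.8]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\abs}[1]{\vert#1\vert}
\newcommand{\Real}{\mathbb R}
\newcommand{\Int}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\Prob}{\mathcal P}
\newcommand{\Cf}{\mathrm C}
\newcommand{\tr}{\mathrm T}
\newcommand{\Ex}{\mathbb E}

\begin{document}

\title[The small boundary property and $\sigma$-compactness]{The small boundary property, $\mathcal Z$-absorption, and $\sigma$-compact spaces of ergodic measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

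\begin{abstract}
Let a countable amenable group act minimally on a compact metrizable space. It is shown that the action has the small boundary property if its space of ergodic measures is $\sigma$-compact. Neither freeness nor the uniform Rokhlin property is assumed. The condition is exact: every Polish space which is not $\sigma$-compact is the space of ergodic measures of a minimal homeomorphism of positive mean dimension.

As an application, the crossed product of a free minimal action with a $\sigma$-compact space of ergodic measures is $\mathcal Z$-absorbing if the action has Cuntz comparison of open sets, or if the group is infinite and has locally subexponential growth.
\end{abstract}

\maketitle

\section{Introduction}

A topological dynamical system $(X,\Gamma)$ has the small boundary property (SBP) if $X$ has a basis of open sets whose boundaries are null for all invariant probability measures (\cite{LW}). For a minimal homeomorphism of an infinite space, this is the same as zero mean dimension (\cite{LW}, \cite{Lind}), and it makes the crossed product absorb the Jiang-Su algebra $\mathcal Z$ (\cite{EN-MD0}). In this paper, we determine when the (SBP) is forced by the topology of the space of ergodic measures. The simplex $\mathcal M_1(X,\Gamma)$ of invariant probability measures is denoted by $\Delta$, and its extreme boundary by $\partial\Delta$.

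For minimal homeomorphisms, countability of $\partial\Delta$ is a classical sufficient condition (\cite{SW}). Elliott and Niu showed that compactness of $\partial\Delta$ suffices for actions of infinite amenable groups with the uniform Rokhlin property (URP) (Theorem 4.6 of \cite{EN}). The (URP) asks for disjoint towers with F{\o}lner shapes whose complement is uniformly small in measure. It holds for free minimal actions of $\Int^d$ (\cite{Niu-Zd}) and of other abelian groups (\cite{Nar24}), but for general amenable groups it is an open problem (see \cite{Nar24}, \cite{Vac}). It turns out not to be needed:

\begin{thm}[Theorem \ref{main}]\label{A}
Let $\Gamma$ be a countable amenable group acting minimally on a compact metrizable space $X$. If $\partial\Delta$ is $\sigma$-compact, in particular if $\Delta$ is a Bauer simplex, then $(X,\Gamma)$ has the (SBP).
\end{thm}

Minimality may be replaced by a marker condition, which for free actions is also necessary (Corollary \ref{free}) and is not automatic (Example \ref{spheres}).

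Every non-empty Polish space is the space of ergodic measures of some minimal homeomorphism (\cite{Hay}, \cite{Dow}). The next theorem shows that no weaker condition on this space will do.

\begin{thm}[cf.~Theorems \ref{main} and \ref{converse}]\label{B}
For a non-empty Polish space $E$, the following are equivalent:
\begin{enumerate}
\item $E$ is $\sigma$-compact;
\item every minimal action of a countable amenable group with $\partial\Delta\cong E$ has the (SBP);
\item every minimal homeomorphism with $\partial\Delta\cong E$ has mean dimension zero.
\end{enumerate}
\end{thm}

For instance, there is a minimal homeomorphism of positive mean dimension whose space of ergodic measures is homeomorphic to the irrationals. By the recent preprint \cite{OAI}, its crossed product is not $\mathcal Z$-absorbing. In contrast, the trace simplex of a standard non-$\mathcal Z$-absorbing Villadsen algebra is the Poulsen simplex (\cite{ELN}).

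In \cite{EN}, $\mathcal Z$-absorption is obtained from compactness of $\partial\Delta$, the (URP), and Cuntz comparison of open sets (COS). We remove the (URP) for all groups. We also remove the (COS) for groups of locally subexponential growth, that is, groups whose finitely generated subgroups have subexponential growth.

\begin{thm}[Theorem \ref{Z}]\label{C}
Let $(X,\Gamma)$ be a free minimal action of a countably infinite amenable group, with $\partial\Delta$ $\sigma$-compact. If $(X,\Gamma)$ has the (COS), or if $\Gamma$ has locally subexponential growth, then $\Cf(X)\rtimes\Gamma$ is $\mathcal Z$-absorbing.
\end{thm}

The second case rests on a comparison theorem for arbitrary compact metrizable spaces (Theorem \ref{comparison}). Comparison was known for minimal actions of groups of polynomial growth (\cite{Nar22}). It was also known on zero-dimensional spaces, first for subexponential growth (\cite{DZ}) and recently for all amenable groups (\cite{GL}).

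The main step towards Theorem \ref{A} is to construct almost invariant partitions of unity of constant trace without towers (Theorem \ref{partition}). It uses a lemma of Petridis from additive combinatorics (\cite{Pet}). The passage from such partitions to the (SBP) follows the idea of \cite{EN}, and $\sigma$-compactness then enters through the Baire category theorem.

Two questions are not settled here: whether the (COS) can be dropped from Theorem \ref{C} for all amenable groups, and whether free minimal actions have the (URP) when nothing is assumed about $\Delta$.

\section{Almost invariant partitions of unity}

Throughout, $\Gamma$ is a countable discrete amenable group acting by homeomorphisms on a non-empty compact metrizable space $X$. Functions are real-valued, and $\mu(f)$ stands for $\int f\,d\mu$.

\begin{defn}
The system $(X,\Gamma)$ has \emph{small markers} if for every $\eps>0$ there is an open set $U$ such that $\Gamma U=X$ and $\mu(U)<\eps$ for all $\mu\in\Delta$.
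\end{defn}

A minimal system on an infinite space has small markers, since a small neighbourhood of a point has many disjoint translates. The same holds if $\Gamma$ is infinite and $(X,\Gamma)$ has the \emph{marker property}: for each finite $L\subseteq\Gamma$ there is an open set $U$ with $\Gamma U=X$ whose translates $\gamma U$, $\gamma\in L$, are disjoint.

\begin{thm}\label{partition}
Assume that $(X,\Gamma)$ has small markers. For any $n\in\mathbb N$, any finite $K\subseteq\Gamma$, and any $\eps>0$, there are continuous functions $0=q_0\leq q_1\leq\cdots\leq q_n=1$ such that, for all $i$, all $\gamma\in K$, and all $\mu\in\Delta$,
\begin{enumerate}
\item $\abs{\mu(q_i)-i/n}<\eps$,
\item $\mu(q_i-q_i^2)<\eps$, and
\item $\mu(\abs{q_i\circ\gamma-q_i})<\eps$.
\end{enumerate}
\end{thm}

The differences $q_i-q_{i-1}$ are the approximate projections which in \cite{EN} come from the (URP). Three lemmas are needed for the proof. The first is a measure-theoretic form of the lemma of Petridis.

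\begin{lem}[cf.~\cite{Pet}]\label{petridis}
Let $K\subseteq\Gamma$ be finite and contain the identity, and let $\eta>0$. There is a non-empty finite set $T\subseteq\Gamma$ such that
$$\mu(KTV)\leq(1+\eta)\mu(TV)$$
for every Borel set $V\subseteq X$ and every $\mu\in\Delta$.
\end{lem}

\begin{proof}
For finite $S\subseteq\Gamma$, put $d(S)=\abs{KS}-(1+\eta)\abs S$. Then $d(S\gamma)=d(S)$ and
$$d(S\cup S')+d(S\cap S')\leq d(S)+d(S').$$
By amenability, there is a non-empty $T$ with $d(T)\leq0$; take one of least cardinality. Then $d(T)\leq d(T')$ for all $T'\subseteq T$, and so
$$d(S\cup T\gamma)\leq d(S)+d(T\gamma)-d(S\cap T\gamma)\leq d(S).$$
By induction, $\abs{KTA}\leq(1+\eta)\abs{TA}$ for every finite $A\subseteq\Gamma$.

Let $F\subseteq\Gamma$ be finite, and put $F'=(KT)^{-1}F$. Applying the last inequality to the set $A=\{\gamma\in F':\gamma x\in V\}$ gives
$$\sum_{\gamma\in F}1_{KTV}(\gamma x)\leq\abs{KTA}\leq(1+\eta)\abs{TA}\leq(1+\eta)\sum_{\gamma\in TF'}1_{TV}(\gamma x),\quad x\in X.$$
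Hence $\abs F\mu(KTV)\leq(1+\eta)\abs{TF'}\mu(TV)$. Now let $F$ run through a left F{\o}lner sequence.
\end{proof}

\begin{lem}\label{diffuse}
Assume that $(X,\Gamma)$ has small markers. For any finite $K\subseteq\Gamma$ and $\eta>0$, there are a continuous function $w:X\to[0,1]$ and $\delta\in(0,1)$ such that, with $W_t=\{w>t\}$,
$$\mu(\{\abs{w-t}\leq\delta\})<\eta\quad\text{and}\quad\mu(W_t\,\triangle\,\gamma^{-1}W_t)\leq2\eta,\qquad t\in\Real,\ \gamma\in K,\ \mu\in\Delta.$$
\end{lem}

\begin{proof}
Add the identity to $K$, and take $T$ from Lemma \ref{petridis}. Choose an open set $U$ with $\mu(U)<\eta/\abs T$ for all $\mu\in\Delta$ and $\gamma_1U\cup\cdots\cup\gamma_mU=X$. Choose a continuous $\phi:X\to[0,1]$ with $\{\phi>0\}=U$, and put
$$v(x)=\max_{1\leq i\leq m}\frac im\,\phi(\gamma_i^{-1}x),\qquad w(x)=\max_{\gamma\in T}v(\gamma^{-1}x).$$
Then $v>0$ everywhere. For $t>0$, the sets $\{\phi=mt/i\}$, $i=1,...,m$, are disjoint subsets of $U$. Hence, by invariance,
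$$\mu(\{v=t\})\leq\sum_{i=1}^m\mu(\{\phi=mt/i\})\leq\mu(U).$$
So $\mu(\{w=t\})<\eta$ for all $t$ and all $\mu\in\Delta$.

If no $\delta$ satisfied the first inequality, there would be $\mu_j\to\mu$ and $t_j\to t$ such that $\mu_j(\{\abs{w-t_j}\leq1/j\})\geq\eta$. This would give $\mu(\{w=t\})\geq\eta$, a contradiction.

Finally, $W_t=T\{v>t\}$. So $\mu(KW_t\setminus W_t)\leq\eta$, and the second inequality follows.
\end{proof}

\begin{lem}\label{joining}
Let $J$ be a compact interval. Let $\tau_j:X\to J$ be continuous and let $\mu_j\in\Delta$, with $\mu_j(\abs{\tau_j\circ\gamma-\tau_j})\to0$ for each $\gamma\in\Gamma$. Assume that the images of $\mu_j$ under $x\mapsto(\tau_j(x),x)$ converge to a measure $\lambda$ on $J\times X$, with marginals $m$ and $\mu$. Then
$$\lambda=\int\delta_t\otimes\nu_t\,dm(t),\qquad\nu_t\in\Delta.$$
If $\mu$ is ergodic, then $\lambda=m\otimes\mu$.
\end{lem}

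\begin{proof}
Let $b\in\Cf(J\times X)$ and $\gamma\in\Gamma$. By uniform continuity, the $\mu_j$-integrals of $b(\tau_j(x),\gamma x)$ and $b(\tau_j(\gamma x),\gamma x)$ have the same limit. The second integral equals that of $b(\tau_j(x),x)$. So $\lambda$ is invariant under $\mathrm{id}\times\gamma$, and by uniqueness of disintegration almost all $\nu_t$ are invariant. If $\mu=\int\nu_t\,dm(t)$ is extreme, then $\nu_t=\mu$ for almost all $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{partition}]
Take $w$ and $\delta$ from Lemma \ref{diffuse}, with $\eta=\eps/3$. We shall cut $w$ at a slowly varying level, obtained as a fixed point.

Put $H(t)=\min\{1,\max\{0,t/\delta\}\}$, and choose $\theta\in(0,1/2)$ with $4\theta/\delta<\eps$. For $p\in[0,1]$, define
$$G_p(t,x)=(1-\theta)t+\frac\delta2\big(p-H(t-w(x))\big).$$
As a function of $t$, this is non-decreasing and $(1-\theta)$-Lipschitz, and it maps $[0,2]$ into itself. So, for a non-empty finite set $F\subseteq\Gamma$, the equation
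\begin{equation}\label{fixed}
\tau(x)=\frac1{\abs F}\sum_{s\in F}G_p(\tau(sx),sx)
\end{equation}
has a unique solution $\tau_p\in\Cf(X,[0,2])$, by the contraction principle. Iterating from $0$ shows that $\tau_p$ is non-decreasing in $p$. Put
$$q_i=H(\tau_{i/n}-w),\quad 0<i<n.$$
Integrating \eqref{fixed} gives
$$\frac in-\mu(q_i)=\frac{2\theta}\delta\mu(\tau_{i/n})\in[0,\eps),\quad\mu\in\Delta,$$
which is (1).

By \eqref{fixed}, $\norm{\tau_p\circ\gamma-\tau_p}_\infty\leq2\abs{F\gamma\triangle F}/\abs F$. Consider the continuous functions
$$b(t,x)=H(t-w(x))-H(t-w(x))^2,\qquad b_\gamma(t,x)=\abs{H(t-w(\gamma x))-H(t-w(x))}.$$
Note that $1-H(t-w)=\delta^{-1}\int_0^\delta1_{W_{t-r}}\,dr$. So Lemma \ref{diffuse} gives $\nu(b(t,\cdot))\leq\eta$ and $\nu(b_\gamma(t,\cdot))\leq2\eta$ for all $t$, all $\nu\in\Delta$, and all $\gamma\in K$.

Suppose that (2) or (3) failed for every $F$ in a right F{\o}lner sequence. Along a subsequence, Lemma \ref{joining} would give a measure $\lambda$ with $\lambda(b)\geq\eps$, or with $\lambda(b_\gamma)\geq\eps$ for some $\gamma\in K$. By the disintegration of $\lambda$, these integrals are at most $2\eta<\eps$. So some $F$ satisfies (2) and (3), as desired.
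\end{proof}

\section{The case that $\partial\Delta$ is $\sigma$-compact}

We shall use the following criterion (Lemma 2.5 of \cite{EN}, after \cite{Lind}). The (SBP) holds if, and only if, for each $\eta>0$ the set
\begin{equation}\label{criterion}
\{g\in\Cf(X):\mu(g^{-1}(0))<\eta\text{ for all }\mu\in\Delta\}
\end{equation}
is dense in $\Cf(X)$. The function $(g,\mu)\mapsto\mu(g^{-1}(0))$ is upper semicontinuous. So the set \eqref{criterion} is open, and it remains open if $\Delta$ is replaced by any compact set of measures.

\begin{thm}\label{main}
Assume that $(X,\Gamma)$ has small markers, and let $C\subseteq\partial\Delta$ be $\sigma$-compact. Then the functions $g$ such that $\mu(g^{-1}(0))=0$ for all $\mu\in C$ form a residual subset of $\Cf(X)$.

In particular, if $\partial\Delta$ is $\sigma$-compact, then $(X,\Gamma)$ has the (SBP).
\end{thm}

\begin{proof}
By the Baire category theorem, it is enough to take $C$ compact and prove the following. For $f\in\Cf(X)$ and $\eps,\eta>0$, there is $g\in\Cf(X)$ with $\norm{f-g}_\infty\leq\eps$ and $\mu(g^{-1}(0))<\eta$ for all $\mu\in C$.

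Fix $n>1/\eta$ and finite sets $K_j$ increasing to $\Gamma$. Let $q_i^{(j)}$ be given by Theorem \ref{partition} for $n$, $K_j$, and $1/j$. Put
$$\psi_j=\frac1n\sum_{i=1}^nq_i^{(j)},\qquad g_j=f-\eps\psi_j.$$
Suppose that for each $j$ there is $\mu_j\in C$ with $\mu_j(g_j^{-1}(0))\geq\eta$. Passing to a subsequence, one may assume that the images of $\mu_j$ under $x\mapsto(\psi_j(x),x)$ converge to a measure $\lambda$, with marginals $m$ and $\mu$.

By (1) and (2) of Theorem \ref{partition}, the $\mu_j$-law of $(q_1^{(j)},...,q_n^{(j)})$ tends to the uniform law on the $n$ non-decreasing $0$--$1$ vectors which end in $1$. So $m$ is uniform on $\{1/n,2/n,...,1\}$. Since $C$ is compact, $\mu$ is ergodic. By (3) and Lemma \ref{joining}, $\lambda=m\otimes\mu$. The set $\{(t,x):f(x)=\eps t\}$ is closed, and hence
$$\eta\leq\lambda(\{(t,x):f(x)=\eps t\})=\frac1n\sum_{i=1}^n\mu(\{f=\eps i/n\})\leq\frac1n,$$
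a contradiction. So some $g_j$ has the desired properties.

If $C=\partial\Delta$, then a set which is null for all $\mu\in C$ is null for all $\mu\in\Delta$, by the ergodic decomposition. The criterion \eqref{criterion} then gives the (SBP).
\end{proof}

Theorem \ref{A} follows, as the case of a finite space is trivial.

\begin{cor}\label{free}
Let $\Gamma$ be infinite, let the action be free, and let $\partial\Delta$ be $\sigma$-compact. Then the marker property, the existence of small markers, the (SBP), and the (URP) are equivalent.
\end{cor}

\begin{proof}
The marker property gives small markers, and these give the (SBP) by Theorem \ref{main}. For free actions, the (SBP) implies the (URP) (Theorem 3.13 of \cite{KS}), and the (URP) implies the marker property (Section 3.2 of \cite{Nar24}).
\end{proof}

\begin{example}\label{spheres}
A free action with a Bauer simplex need not have the (SBP). The following is a dynamical reading of a fibration of Dranishnikov (\cite{Dra}).

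Let $\Gamma=\bigoplus_{i\geq1}\Int/2\Int$ act on $X=\prod_{i\geq1}S^{2^i}$ by the antipodal maps. The action is free, and $\partial\Delta\cong\prod_i\Real\mathrm P^{2^i}$ is compact. If the (SBP) held, then Corollary \ref{free} and Theorem \ref{partition} (with $n=2$) would give $q\in\Cf(X)$ whose variance exceeds $1/8$ for every $\mu\in\Delta$. One may assume that $q$ depends only on the first $m$ coordinates. Then $q$ is non-constant on every orbit of $(\Int/2\Int)^m$.

The non-trivial Fourier coefficients of $q$ along these orbits form a nowhere vanishing section of the bundle
$$\bigoplus_{\varnothing\neq S\subseteq\{1,...,m\}}\ \bigotimes_{i\in S}\xi_i$$
over $\prod_{i\leq m}\Real\mathrm P^{2^i}$, where the $\xi_i$ are the tautological line bundles. But the top Stiefel--Whitney class $\prod_S\sum_{i\in S}w_1(\xi_i)$ is non-zero, since its lexicographically leading monomial is $\prod_iw_1(\xi_i)^{2^{i-1}}$.
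\end{example}

\section{Comparison and $\mathcal Z$-absorption}

Let us first prove a comparison theorem, which needs neither freeness nor any assumption on $\Delta$. The proof adapts the stable allocations of \cite{BB}, in the fixed point form of \cite{Fle}, with repeated preference lists as in \cite{Kir}. The growth condition is used as in \cite{DZ}, and also to make the allocation unique, hence continuous.

\begin{thm}\label{comparison}
Let $\Gamma$ have locally subexponential growth. Let $A\subseteq X$ be closed and $B\subseteq X$ open, with $\sup_{\mu\in\Delta}\mu(A)<\inf_{\mu\in\Delta}\mu(B)$. Then there are $\gamma_1,...,\gamma_n\in\Gamma$ and open sets $U_{k,i}$, $0\leq k\leq7$, $1\leq i\leq n$, which cover $A$, such that for each $k$ the sets $\gamma_iU_{k,i}$ are disjoint subsets of $B$.
\end{thm}

\begin{proof}
By compactness of $\Delta$, there are continuous functions $1_A\leq\alpha\leq1$ and $0\leq\beta\leq2\cdot1_B$ with $2\sup_\mu\mu(\alpha)<\inf_\mu\mu(\beta)$. For a sufficiently invariant two-sided F{\o}lner set $F$,
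$$2\max_{y\in X}\sum_{\gamma\in F}\alpha(\gamma^{-1}y)<\min_{x\in X}\sum_{\gamma\in F}\beta(\gamma x).$$
Let $\Gamma_0$ be the subgroup generated by $F$. Fix $x\in X$, and write $\alpha_s=\alpha(sx)$ and $\beta_s=\beta(sx)$ for $s\in\Gamma_0$. Estimating $\sum_{s\in S}\sum_{\gamma\in F}\alpha_s\beta_{\gamma s}$ in two ways gives
\begin{equation}\label{hall}
2\sum_{s\in S}\alpha_s\leq\sum_{t\in FS}\beta_t,\quad S\subseteq\Gamma_0\text{ finite}.
\end{equation}
Choose $\ell$ with $\abs{(F^{-1}F)^\ell}<2^\ell$. Let $\gamma_1,...,\gamma_n$ consist of $\ell$ consecutive blocks, each of which lists $F$, and put $\theta=2^{-1/n}$.

\emph{The allocation.} Regard a pair $(i,s)$ as an edge with source $s$ and target $t=\gamma_is$. Consider the equations
$$o_i(s)=\Big(\alpha_s-\sum_{j<i}c_j(s)\Big)_+,\qquad\theta^ic_i(s)=\Big(\beta_t-\sum_{j>i}\theta^jo_j(\gamma_j^{-1}t)\Big)_+.$$
The composite map $o\mapsto c\mapsto o$ is order preserving on $[0,1]$-valued families. By Tarski's theorem, there is a solution with least $o$, and hence with greatest $c$. For any solution, put $m_i=\min\{o_i,c_i\}$. Telescoping gives
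\begin{align}
\sum_{j\leq i}m_j(s)&=\min\Big\{\alpha_s,\ \sum_{j\leq i}c_j(s)\Big\},\label{source}\\
\sum_{j\geq i}\theta^jm_j(\gamma_j^{-1}t)&=\min\Big\{\beta_t,\ \sum_{j\geq i}\theta^jo_j(\gamma_j^{-1}t)\Big\}.\label{target}
\end{align}

\emph{Uniqueness and continuity.} Let $m$ come from the least solution and $m'$ from any other, and put $z_j=m_j-m_j'$. By \eqref{source}, $Z_i(s):=\sum_{j\leq i}z_j(s)\geq0$. With $Z=\sum_iZ_i$ and $\kappa=(1-\theta)\theta^n$, summation by parts gives
$$\sum_j\theta^jz_j(s)\geq\kappa Z(s),\qquad\sum_j\abs{z_j(s)}\leq2Z(s).$$
By \eqref{target}, $\sum_j\theta^jz_j(\gamma_j^{-1}t)\leq0$ for every $t$. Let $\omega(s)=e^{-r\abs s}$, where $\abs s$ is the word length with respect to $F$, and $r>0$ is so small that $\abs{\omega(\gamma s)-\omega(s)}\leq\kappa\omega(s)/4$ for $\gamma\in F$. By the growth condition, $\omega$ is summable. Therefore
$$0\geq\sum_s\sum_j\omega(\gamma_js)\theta^jz_j(s)\geq\frac\kappa2\sum_s\omega(s)Z(s),$$
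and so $m=m'$.

The set of triples $(x,o,c)$ which solve the equations is compact, so $m$ depends continuously on $x$. By uniqueness, $m$ is also equivariant. Thus $m_i(s)=\tilde m_i(sx)$ for continuous functions $\tilde m_i$ on $X$.

\emph{Passed edges.} Call $(i,s)$ \emph{passed} if $o_i(s)>c_i(s)$. This is so if $m_j(s)>0$ for some $j>i$, and also if $\sum_jm_j(s)<\alpha_s$. By \eqref{target}, the target $t$ of a passed edge $(i,s)$ satisfies
\begin{equation}\label{full}
\sum_{j\geq i}\theta^jm_j(\gamma_j^{-1}t)=\beta_t,\qquad m_j(\gamma_j^{-1}t)=0\quad(j<i).
\end{equation}

Let us show that $\sum_j\tilde m_j(x)=1$ if $x\in A$. Otherwise, all edges with source in $S_0=\{e\}$ are passed. Assume that $r<\ell$, and that all edges of block $\ell-r$ with source in $S_r$ are passed. Let $S_{r+1}$ be the set of sources of those edges which have positive $m$, lie in a block numbered at least $\ell-r$, and have target in $FS_r$. By \eqref{source}, \eqref{full}, and \eqref{hall},
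$$\sum_{s\in S_{r+1}}\alpha_s\geq\sum_{t\in FS_r}\beta_t\geq2\sum_{s\in S_r}\alpha_s.$$
Moreover, all edges of earlier blocks with source in $S_{r+1}$ are passed, so the induction continues. It yields $S_\ell\subseteq(F^{-1}F)^\ell$ with $\abs{S_\ell}\geq2^\ell$, contrary to the choice of $\ell$.

\emph{The cover.} Define
\begin{align*}
U_{0,i}&=\{x:\tilde m_i(x)>0,\text{ and }\tilde m_j(x)>0\text{ for some }j>i\},\\
U_{k,i}&=\Big\{x:\sum_{j<i}\tilde m_j(\gamma_j^{-1}\gamma_ix)<\frac k2<\sum_{j\leq i}\tilde m_j(\gamma_j^{-1}\gamma_ix)\Big\},\quad k=1,...,7.
\end{align*}
For fixed $k$, the sets $\gamma_iU_{k,i}$ are disjoint: this is clear for $k\geq1$, and follows from \eqref{full} for $k=0$. They lie in $B$ by \eqref{target}. A point $x\in A$ outside the sets $U_{0,i}$ has $\tilde m_i(x)=1$ for some $i$. By \eqref{target}, $\sum_j\tilde m_j(\gamma_j^{-1}\gamma_ix)\leq4$, and so $x\in U_{k,i}$ for some $k\geq 1$.
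\end{proof}

Recall from \cite{Niu} that the (COS) asks for $\lambda\in(0,1]$ and $m\in\mathbb N$ with the following property. If $U,V$ are open and $\mu(U)<\lambda\mu(V)$ for all $\mu\in\Delta$, then a positive function with open support $U$ is Cuntz subequivalent, over $\Cf(X)\rtimes\Gamma$, to $m$ copies of one with open support $V$.

\begin{thm}\label{Z}
Let $\Gamma$ be infinite, let $(X,\Gamma)$ be free and minimal, and let $\partial\Delta$ be $\sigma$-compact. If $(X,\Gamma)$ has the (COS), or if $\Gamma$ has locally subexponential growth, then $\Cf(X)\rtimes\Gamma$ is $\mathcal Z$-absorbing.
\end{thm}

\begin{proof}
By Corollary \ref{free}, the system has the (SBP) and the (URP). For free minimal systems, these two properties and the (COS) imply $\mathcal Z$-absorption (Theorem 5.4 of \cite{LW} and Theorem 4.8 of \cite{Niu-Z}).

The conclusion of Theorem \ref{comparison} is weak $7$-comparison in the sense of \cite{Nar24}. In the presence of the (URP), this implies comparison (Section 3.2 of \cite{Nar24}). A free action with comparison and the (SBP) is almost finite (Theorem 6.1 of \cite{KS}), and a free minimal almost finite action has a $\mathcal Z$-absorbing crossed product (Theorem 12.4 of \cite{Kerr}).
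\end{proof}

Since Theorem \ref{main} does not need freeness, it also extends Theorem 4.9 of \cite{EN}.

\begin{cor}
Let $A$ be a unital separable AH algebra with diagonal maps and no finite-dimensional quotient, and let $D$ be its diagonal subalgebra. If $\partial\tr(A)$ is $\sigma$-compact, then $(D,\tr(A)|_D)$ has the (SBP). If, in addition, $A$ is simple, then $A$ is $\mathcal Z$-absorbing.
\end{cor}

\begin{proof}
The constant permutation matrices of the building blocks give a locally finite group $\Gamma$ of unitaries of $A$ which normalizes $D=\Cf(X)$. For each building block, restriction identifies the tracial states with the permutation invariant states of the diagonal. In the limit, $\tr(A)\cong\mathcal M_1(X,\Gamma)$.

The matrix sizes tend to infinity, as there is no finite-dimensional quotient. So the sum of the first diagonal matrix units of a late building block defines a small marker, and Theorem \ref{main} applies. The last statement then follows from Proposition 4.10 of \cite{EN}.
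\end{proof}

\section{The case that $\partial\Delta$ is not $\sigma$-compact}

In this section, let us prove the converse which completes Theorem \ref{B}.

\begin{thm}\label{converse}
Let $E$ be a Polish space which is not $\sigma$-compact. There is a minimal homeomorphism of an infinite compact metrizable space which does not have the (SBP), and whose space of ergodic measures is homeomorphic to $E$.
\end{thm}

The starting point is the block construction of \cite{Vil}, \cite{LW}, and \cite{GK}. We attach labels to the blocks to make the extreme boundary zero-dimensional, then enlarge this boundary to $E$, and finally realize the result by a homeomorphism.

\subsection{Markov sequences}
Write $\Prob(C)$ for the probability measures on a compact space $C$, and $\norm\cdot$ for the total variation norm. A \emph{Markov sequence} consists of non-empty compact metrizable spaces $C_k$, $k\geq0$, and continuous affine maps $\Lambda_k:\Prob(C_{k+1})\to\Prob(C_k)$. Its \emph{limit} is $\Sigma=\varprojlim\Prob(C_k)$. For $h\in\Cf(C_m)$ and $\mu=(\mu_k)\in\Sigma$, put $\mu(h)=\mu_m(h)$.

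Each $\mu\in\Sigma$ determines a Markov chain $(c_k)$ which runs downwards: $c_k$ has law $\mu_k$, and its conditional law given $c_{k+1},c_{k+2},...$ is $\Lambda_k(\delta_{c_{k+1}})$. We use the standard fact that $\mu$ is extreme if, and only if, the tail $\sigma$-algebra of this chain is trivial (see \cite{Dyn}).

Put $N_k=2^{k+2}$, $L_0=1$, and $L_{k+1}=N_kL_k$. Call a Markov sequence \emph{cubical} if $C_k=[0,1]^{L_k}\times Q$ for a fixed compact space $Q$, and
$$\Lambda_k=\frac1{N_k}\sum_{0\leq i<N_k}(\lambda_{k,i})_*,$$
where $\lambda_{k,i}:C_{k+1}\to C_k$ is continuous and its first component is the $i$-th block map $(y,q)\mapsto(y_{iL_k+t})_{0\leq t<L_k}$. The second component is arbitrary.

\subsection{A zero-dimensional extreme boundary}
Let $P$ be the simplex of probability vectors on the four \emph{labels} $(0,+)$, $(0,-)$, $(1,+)$, $(1,-)$, which are identified with its vertices.

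\begin{lem}\label{cut}
Let $(C_k,\lambda_{k,i})$ be a cubical sequence, let $h\in\Cf(C_m)$, and let $a<b$. There is a cubical sequence $(C_k\times P,\lambda'_{k,i})$, with $\lambda'_{k,i}$ lifting $\lambda_{k,i}$, such that the extreme boundary of its limit has a clopen subset which contains all extreme points $\mu$ with $\mu(h)<a$ and none with $\mu(h)>b$.
\end{lem}

\begin{proof}
Choose continuous $r_0,r_1:\Real\to[0,1]$ with $\{r_0>0\}=(b,\infty)$ and $\{r_1>0\}=(-\infty,a)$. Every real number has a neighbourhood on which one of the two vanishes. Let $M(t)$ be the stochastic matrix under which the label $(j,\pm)$ stays fixed with probability $1-r_j(t)$, and moves to each of $(1-j,+)$ and $(1-j,-)$ with probability $r_j(t)/2$.

For $p\in P$, divide $[0,1]$ into four consecutive intervals $I_s(p)$ of lengths $p(s)$. Define $\pi_{k,i}(p)\in P$ by
$$\pi_{k,i}(p)(s)=N_k\,\big|I_s(p)\cap[i/N_k,(i+1)/N_k]\big|,\quad0\leq i<N_k.$$
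These points depend continuously on $p$, their average is $p$, and all but at most three of them are vertices.

For $k\geq m$ and $c\in C_k$, let $h_k(c)$ be the integral of $h$ against the image of $\delta_c$ in $\Prob(C_m)$. Put
$$\lambda'_{k,i}(c,p)=\Big(\lambda_{k,i}(c),\ \pi_{k,i}\big(pM(h_{k+1}(c))\big)\Big),\quad k\geq m,$$
and $\lambda'_{k,i}=\lambda_{k,i}\times\mathrm{id}$ for $k<m$.

Let $\mu$ be an extreme point of the new limit, with chain $(c_k,p_k)$. Write $H_k=h_k(c_k)$ and $t=\mu(h)$. Then $(H_k)$ is a bounded reverse martingale, so $H_k\to t$ almost surely. Also
\begin{equation}\label{labels}
\Ex\big[p_k\mid(c_j,p_j)_{j>k}\big]=p_{k+1}M(H_{k+1}),\quad k\geq m.
\end{equation}
Since $\sum3/N_k<\infty$, almost surely $p_k$ is a vertex for all large $k$, and it is then a label charged by $p_{k+1}M(H_{k+1})$. One of $r_0,r_1$ vanishes on an interval $I=(t-\delta,t+\delta)$. So, at large levels, the first coordinate of the label can change in only one direction, and the label changes at most once. Thus $p_k$ is eventually equal to a label $s(\mu)$, which is not random, by tail triviality.

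Taking expectations in \eqref{labels} and letting $k\to\infty$ gives $s(\mu)M(t)=s(\mu)$. Hence $t\leq b$ if $s(\mu)=(0,\pm)$, and $t\geq a$ if $s(\mu)=(1,\pm)$. It remains to show that $s$ is locally constant on the extreme boundary, for then $s^{-1}(\{(0,+),(0,-)\})$ is the required set.

By symmetry, assume that $s(\mu)=(j,+)$. Define
$$\ell(p)=\begin{cases}p(j,+)-p(j,-),&\text{if }r_j\text{ vanishes on }I,\\ p(j,+),&\text{otherwise.}\end{cases}$$
In both cases $\ell(pM(t'))\leq\ell(p)$ for $t'\in I$. Moreover, $\abs\ell\leq1$, $\ell(s(\mu))=1$, and $\ell\leq0$ at the other labels. Choose $k\geq m$ such that
$$\Ex_\nu\ell(p_k)>\frac12\quad\text{and}\quad\Ex_\nu\abs{H_k-t}<\frac\delta4$$
hold for $\nu=\mu$. These are open conditions on $\nu$. Let $\nu$ be an extreme point satisfying them.

By Doob's maximal inequality, the event that $H_l\notin I$ for some $l\geq k$ has $\nu$-probability less than $1/4$. Run the chain from a level $n>k$ down to $k$, and stop it at the first level $l$ with $H_l\notin I$. By \eqref{labels}, the stopped process $\ell(p_l)$ is a supermartingale. Hence
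$$\Ex_\nu\ell(p_k)\leq\Ex_\nu\ell(p_n)+\frac12.$$
Letting $n\to\infty$ gives $\ell(s(\nu))>0$, and so $s(\nu)=s(\mu)$, as desired.
\end{proof}

\begin{prop}\label{zero-dim}
There is a cubical sequence whose limit has a zero-dimensional extreme boundary.
\end{prop}

\begin{proof}
Start with $Q$ a point, and apply Lemma \ref{cut} repeatedly, so that $Q=P^n$ at stage $n$. Choose a countable dense set of continuous functions at each level of each stage. Arrange that each of these functions is treated, with each pair of rationals $a<b$, at some later stage. The maps are compatible, and they define a cubical sequence with $Q=P^{\mathbb N}$. Let $\Sigma$ be its limit.

By the tail criterion, extreme points of $\Sigma$ project to extreme points at every stage. So the clopen sets of Lemma \ref{cut} pull back to clopen subsets of $\partial\Sigma$. The sets $\{\mu:\mu(h)<r\}$, with $h$ one of the chosen functions, form a subbasis of $\partial\Sigma$. If $\mu(h)<a<b<r$, the clopen set attached to $(h,a,b)$ contains $\mu$ and lies in this subbasic set. Hence $\partial\Sigma$ is zero-dimensional.
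\end{proof}

\subsection{Enlarging the extreme boundary}
The next lemma is a relative version of Haydon's theorem (\cite{Hay}) that every Polish space is the extreme boundary of a simplex.

\begin{lem}\label{enlarge}
Let $(C_k,\Lambda_k)$ be a Markov sequence whose limit $\Sigma$ has more than one point. Let $E$ be a Polish space containing $E_0=\partial\Sigma$ as a closed subspace. Then there are finite sets $S_k$ and a Markov sequence $(C_k\sqcup S_k,\Lambda'_k)$, with $\Lambda'_k$ extending $\Lambda_k$, whose limit $\Sigma'$ satisfies $\partial\Sigma'\cong E$.
\end{lem}

\begin{proof}
One may assume that $E'=E\setminus E_0$ is non-empty. Let $\rho\leq1$ be a complete metric for $E$, and put $d(e)=\rho(e,E_0)$. The formula
$$\rho_0(e,e')=\sup_{z\in E}\Big|\frac{\rho(e,z)}{d(e)}-\frac{\rho(e',z)}{d(e')}\Big|$$
defines a compatible metric on $E'$, with $\rho(e,e')\leq d(e)\rho_0(e,e')$. It is complete, since $d$ is bounded away from $0$ along a $\rho_0$-Cauchy sequence.

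\emph{Step 1: nets.} Put $D_0=\varnothing$ and $\rho_1=4\rho_0$. Given $\rho_j$, let $D_j\supseteq D_{j-1}$ be a maximal subset of $E'$ with mutual $\rho_j$-distances at least $1$. It is countable. Fix summable weights $a_v>0$, $v\in D_j$, and let $\phi_j(e)$ be the probability vector on $D_j$ proportional to $a_v(1-\rho_j(e,v))_+$. Then $\phi_j$ is norm continuous on $E'$, and $\phi_j(v)=\delta_v$ for $v\in D_j$. Put
$$\rho_{j+1}(e,e')=2\rho_j(e,e')+2^j\norm{\phi_j(e)-\phi_j(e')}.$$
If $\phi_j(e)$ charges $v$, then
\begin{equation}\label{step}
\rho_0(e,v)<2^{-j-1},\quad\text{and}\quad\norm{\phi_{j-1}(e)-\phi_{j-1}(v)}<2^{1-j}\ \text{ if }j\geq2.
\end{equation}
Let $D=\bigcup_jD_j$, and let the \emph{rank} of $v\in D$ be the least $j$ with $v\in D_j$. Choose finite sets $S_k\subseteq D_k$ increasing to $D$.

Fix a non-extreme point $\omega\in\Sigma$. For $v\in D$, choose $e_v\in E_0$ with $\rho(v,e_v)\leq2d(v)$, and put
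$$u(v)=(1-d(v))e_v+d(v)\omega\in\Sigma.$$

\emph{Step 2: the sequence.} Consider the following random walk on $D$. At a point of rank $1$, it stops. At a point $v$ of rank $j\geq2$, it stops with probability $2^{-j}$, and otherwise moves to a point with law $\phi_{j-1}(v)$. Ranks decrease strictly, so the walk stops eventually.

If the walk meets $S_k$, record the first point of $S_k$ which it meets. If not, and it stops at $v'$, record a random point of $C_k$ with law $u(v')_k$. Let $\Phi_k(v)\in\Prob(C_k\sqcup S_k)$ be the law of the record for the walk started at $v$.

Extend $\Lambda_k$ by $\Lambda_k'(\delta_v)=\Phi_k(v)$ for $v\in S_{k+1}$. Since $S_k\subseteq S_{k+1}$, one has $\Lambda'_k\Phi_{k+1}(v)=\Phi_k(v)$ for all $v\in D$. Note that $\Sigma$ is a closed face of $\Sigma'$.

\emph{Step 3: a map $\Phi:E\to\Sigma'$.} For $e\in E'$, put
$$\Phi^j_k(e)=\sum_v\phi_j(e)(v)\Phi_k(v).$$
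This is the law of the record for the walk with initial law $\phi_j(e)$. Let $j\geq2$ and $v\in D_j$. If $v\in D_{j-1}$, then $\Phi_k(v)=\Phi_k^{j-1}(v)$. If $v$ has rank $j$ and $v\notin S_k$, then
$$\Phi_k(v)=2^{-j}u(v)_k+(1-2^{-j})\Phi_k^{j-1}(v).$$
The remaining case, where $v\in S_k$ has rank $j$, occurs only for $j\leq k$, and then $\Phi_k(v)(C_k)=0$. With \eqref{step}, this gives
$$\norm{\Phi^j_k(e)-\Phi_k^{j-1}(e)}\leq2^{2-j}\quad(j>k),\qquad\Phi^j_k(e)(C_k)\leq\Phi^{j-1}_k(e)(C_k)+2^{2-j}\quad(\text{all }k).$$
By the first estimate, $\Phi_k^j$ converges uniformly, as $j\to\infty$, to a norm continuous extension of $\Phi_k$ to $E'$. By the second, $\Phi_k(e)(C_k)\leq\phi_j(e)(D\setminus S_k)+2^{2-j}$ for every $j$. Hence
\begin{equation}\label{alive}
\lim_{k\to\infty}\Phi_k(e)(C_k)=0,\quad e\in E'.
\end{equation}
Put $\Phi(e)=(\Phi_k(e))_k$ for $e\in E'$, and $\Phi(e)=e$ for $e\in E_0$.

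Consider the walk with initial law $\phi_J(e)$, where $J\geq j$. By \eqref{step}, it stays within $\rho_0$-distance $2^{-j}$ of $e$ up to and including its first point in $D_j$. This has two consequences. First, taking $j=1$, the whole walk lies in
$$B(e)=\{v\in D:\rho(e,v)\leq d(e)/2\}.$$
Second, to record a point of $S_k$ farther than $2^{-j}$ from $e$, the walk must reach its first point in $D_j$ without meeting $S_k$. Having done so, it stops there with probability at least $2^{-j}$, and then the record is in $C_k$. Letting $J\to\infty$, one has
\begin{equation}\label{leak}
\Phi_k(e)(\{v\in S_k:\rho_0(e,v)>2^{-j}\})\leq2^j\,\Phi_k(e)(C_k),\quad e\in E',\ j\geq1.
\end{equation}

\emph{Step 4: $\Phi(E)=\partial\Sigma'$.} Say that $\mu\in\Sigma'$ \emph{concentrates at} $e\in E'$ if $\mu_k(S_k\cap V)\to1$ for every neighbourhood $V$ of $e$. In this case $\mu=\Phi(e)$. Indeed, $\Phi_m$ is norm continuous, and
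$$\Big\Vert\mu_m-\sum_{v\in S_k}\mu_k(\{v\})\Phi_m(v)\Big\Vert\leq\mu_k(C_k),\quad k\geq m.$$
By \eqref{alive} and \eqref{leak}, $\Phi(e)$ concentrates at $e$. So does every $\mu\in\Sigma'$ with $\mu\leq2\Phi(e)$, and hence $\Phi(e)$ is extreme. The points of $E_0$ are extreme because $\Sigma$ is a face.

Conversely, let $\mu\in\partial\Sigma'$, with chain $(c_k)$. The events $\{c_k\in S_k\}$ increase with $k$, and their union is a tail event. If it is null, then $\mu\in\Sigma$, and so $\mu\in E_0$. Otherwise, almost surely, for large $k$ the point $c_k$ lies on a walk started at $c_{k+1}$. Then either $(c_k)$ is eventually constant, or its ranks tend to infinity. By \eqref{step}, $\rho_0(c_k,c_l)<2^{-\mathrm{rank}(c_k)}$ for $l>k$. So $(c_k)$ converges in $E'$, to a point $e$ which is not random. Thus $\mu$ concentrates at $e$, and $\mu=\Phi(e)$.

\emph{Step 5: $\Phi$ is an embedding.} It is continuous on the open set $E'$ and on $E_0$. Let $e_i\in E'$ tend to $e\in E_0$. For fixed $k$, the set $B(e_i)$ eventually misses $S_k$, and $u(v)\to e$ uniformly over $v\in B(e_i)$. So $\Phi(e_i)\to e$, and $\Phi$ is continuous.

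Now let $\Phi(e_i)\to\Phi(e)$, and let us show that $e_i\to e$. This also gives injectivity.

Assume first that $e\in E'$. Given $j$, choose $k$ with $\Phi_k(e)(C_k)<2^{-j-2}$. For large $i$, the same inequality holds for $e_i$, and so $e_i\in E'$. By \eqref{leak}, $\Phi_k(e)$ gives mass more than $1/2$ to the set of points of $S_k$ within $2^{-j}$ of $e$, and likewise for $e_i$. Since $\Phi_k(e_i)\to\Phi_k(e)$ on the finite set $S_k$, these two sets meet for large $i$. So $\rho_0(e,e_i)\leq2^{1-j}$ for large $i$.

Assume next that $e\in E_0$. One may take all $e_i$ in $E'$. Let $O$ be a neighbourhood of $e$ in $\Sigma$, and let $Y$ be the closed convex hull of $\Sigma\setminus O$. By Milman's theorem, $e\notin Y$. If $u(B(e_i))$ misses $O$, then $\Phi_k(e_i)$ is within $2\Phi_k(e_i)(S_k)$ of the image of $Y$ in $\Prob(C_k)$. This distance tends to $0$ for each $k$. So this can happen for only finitely many $i$, as otherwise $e\in Y$.

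Hence there are $v_i\in B(e_i)$ with $u(v_i)\to e$. Since $e$ is extreme and $\omega$ is not, $d(v_i)\to0$ and $e_{v_i}\to e$. Thus $v_i\to e$. Finally, $\rho(e_i,v_i)\leq d(e_i)/2\leq d(v_i)$, and so $e_i\to e$, as desired.
\end{proof}

\subsection{Realization by a minimal homeomorphism}

\begin{lem}\label{realize}
Let $(C_k\sqcup S_k,\Lambda_k')$ be a Markov sequence which extends a cubical sequence, with each $S_k$ finite. Then its limit $\Sigma'$ is affinely homeomorphic to the simplex of invariant measures of a minimal homeomorphism, of an infinite space, which does not have the (SBP).
\end{lem}

\begin{proof}
We choose $0=k_0<k_1<\cdots$ inductively. Write $B_n=C_{k_n}\sqcup S_{k_n}$, $\ell_n=L_{k_n}$, and $M_n=\ell_{n+1}/\ell_n$. Let $\alpha_n:\Cf(B_n)\to\Cf(B_{n+1})$ be dual to the composite of the maps $\Lambda'_k$. We shall define continuous maps $\beta_{n,i}:B_{n+1}\to B_n$, $0\leq i<M_n$, and put
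$$\alpha'_n(f)=\frac1{M_n}\sum_if\circ\beta_{n,i}.$$

\emph{The maps.} Assume that $k_n$ and the maps $\beta_{m,i}$, $m<n$, have been chosen. Choose two finite sets.
\begin{itemize}
\item A set $R_n\subseteq B_n$ such that each $c\in B_n$ has a point $c'\in R_n$ with the following property: the images of $c$ and $c'$ under any composite of the maps $\beta_{m,i}$, including the empty one, are within $1/(n+1)$ of each other.
\item A set $\mathcal G_n\subseteq\Cf(B_n)$ which contains $\alpha_{n-1}(\mathcal G_{n-1})$, $\alpha'_{n-1}(\mathcal G_{n-1})$, and the images, under both composites, of the first $n$ terms of a fixed dense sequence in each $\Cf(B_m)$, $m\leq n$.
\end{itemize}
Now take $k_{n+1}$ large. On $C_{k_{n+1}}$, let $\beta_{n,i}$ be the composite of the maps $\lambda_{k,\cdot}$ whose first component is the $i$-th block of length $\ell_n$. For $v\in S_{k_{n+1}}$, choose the $M_n$ points $\beta_{n,i}(v)$ so that their empirical measure approximates, on $\mathcal G_n$, the image of $\delta_v$ in $\Prob(B_n)$. For large $M_n$, this can be done with an accuracy independent of $v$.

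Finally, replace $\abs{R_n}+2$ of the maps, including the first and the last, by constant maps whose values include all of $R_n$. If $k_{n+1}$ is large enough, then the proportion of replaced indices is at most $2^{-n-2}$, and
\begin{equation}\label{intertwine}
\norm{\alpha_n(f)-\alpha'_n(f)}_\infty<2^{-n},\quad f\in\mathcal G_n.
\end{equation}

Let $\Sigma''$ be the limit of the Markov sequence given by the operators $\alpha_n'$. Elliott's approximate intertwining argument identifies it with $\Sigma'$. Explicitly, regard $\mu\in\Sigma'$ as a sequence of measures $\mu_n$ on $B_n$, and put
$$\mu''_m(f)=\lim_{n\to\infty}\mu_n(\alpha'_{n-1}\cdots\alpha'_mf).$$
By \eqref{intertwine}, the limit exists uniformly in $\mu$, and $\abs{\mu''_n(f)-\mu_n(f)}\leq2^{1-n}$ for $f\in\mathcal G_n$. So $\mu\mapsto\mu''$ is continuous and affine, and the symmetric formula gives its inverse.

\emph{The homeomorphism.} Let $X$ be the inverse limit of the spaces $B_n\times\{0,...,\ell_n-1\}$ under the maps
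$$(c,\,t+i\ell_n)\mapsto(\beta_{n,i}(c),\,t),\quad0\leq t<\ell_n.$$
For $x=(c_n,t_n)_n$, define $\sigma x=(c'_n,t'_n)_n$ by
$$t'_n=t_n+1\bmod\ell_n,\qquad c'_n=\beta_{n,\lfloor t'_{n+1}/\ell_n\rfloor}(c_{n+1}).$$
One has $c'_n=c_n$ whenever $t_n<\ell_n-1$. Since $\beta_{n,0}$ is constant, it follows that $\sigma x\in X$. Since $\beta_{n,M_n-1}$ is constant, subtracting $1$ defines an inverse in the same way. So $\sigma$ is a homeomorphism, and it has an odometer as a factor.

For each $n$, every orbit runs through all values of $t_{n+1}$ with $c_{n+1}$ fixed. So it visits every point of $R_n\times\{0,...,\ell_n-1\}$ at level $n$. By the choice of $R_n$, the homeomorphism $\sigma$ is minimal.

A probability measure on $X$ is invariant if, and only if, its marginal at each level $n$ is the product of a measure on $B_n$ with the uniform measure. Necessity is clear. For sufficiency, note that $\sigma$ changes such a marginal by at most $2/\ell_n$ in norm. Hence $\mathcal M_1(X,\sigma)\cong\Sigma''\cong\Sigma'$.

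\emph{Failure of the (SBP).} Let $f$ be the function on $B_0$ which is $y_0-1/2$ on $C_0=[0,1]\times Q$ and $0$ on $S_0$. Regard it as a function at every level, and on $X$.

If the (SBP) held, then by \eqref{criterion} there would be $g\in\Cf(X)$ with $\norm{g-f}_\infty<1/4$ and $\mu(g^{-1}(0))<1/2$ for all invariant $\mu$. These are open conditions, so one may assume that $g$ comes from a continuous function at some level $m$. By truncation, one may assume that $\abs{g-f}\leq1/4$ on all of $B_m\times\{0,...,\ell_m-1\}$.

For $n>m$, let $J_n$ be the set of integers $t=\sum_{j<n}i_j\ell_j$, $0\leq i_j<M_j$, in which no $i_j$ is a replaced index. Then
$$\abs{J_n}\geq\ell_n\prod_{j\geq0}(1-2^{-j-2})\geq\ell_n/2.$$
For $y\in[0,1]^{J_n}$, let $c(y)\in C_{k_n}$ have coordinates $y_t$ for $t\in J_n$, with the other coordinates fixed. Then
$$\abs{g(c(y),t)-(y_t-1/2)}\leq1/4,\quad t\in J_n.$$
By the Poincar\'e--Miranda theorem, there is $y$ such that $g(c(y),t)=0$ for all $t\in J_n$.

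Push the uniform measure on $\{c(y)\}\times\{0,...,\ell_n-1\}$ down to the lower levels, and take a diagonal limit as $n\to\infty$. This gives an invariant measure $\mu$ with $\mu(g^{-1}(0))\geq1/2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{converse}]
Let $\Sigma$ be the limit of the cubical sequence of Proposition \ref{zero-dim}. It has more than one point: for each $r\in[0,1]$, some point of $\Sigma$ is supported where all cube coordinates are equal to $r$.

The space $\partial\Sigma$ is Polish and zero-dimensional, so it embeds as a closed subspace of $\mathbb N^{\mathbb N}$. By Hurewicz's theorem, $\mathbb N^{\mathbb N}$ embeds as a closed subspace of $E$, since $E$ is not $\sigma$-compact (Theorems 7.8 and 7.10 of \cite{Kec}). Now apply Lemma \ref{enlarge}, and then Lemma \ref{realize}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The implication (1)$\Rightarrow$(2) is Theorem \ref{A}, and (2)$\Rightarrow$(3) follows from Theorem 5.4 of \cite{LW}. A minimal homeomorphism of an infinite space with mean dimension zero has the (SBP) (Theorem 6.2 of \cite{Lind}). So (3)$\Rightarrow$(1) follows from Theorem \ref{converse}.
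\end{proof}

\begin{thebibliography}{99}

\bibitem{BB} M.~Ba\"iou and M.~Balinski, The stable allocation (or ordinal transportation) problem, \emph{Math. Oper. Res.} 27 (2002).

\bibitem{Dow} T.~Downarowicz, The Choquet simplex of invariant measures for minimal flows, \emph{Israel J. Math.} 74 (1991).

\bibitem{DZ} T.~Downarowicz and G.~Zhang, Symbolic extensions of amenable group actions and the comparison property, \emph{Mem. Amer. Math. Soc.} 281 (2023).

\bibitem{Dra} A.~N.~Dranishnikov, A fibration that does not accept two disjoint many-valued sections, \emph{Topology Appl.} 35 (1990).

\bibitem{Dyn} E.~B.~Dynkin, Sufficient statistics and extreme points, \emph{Ann. Probab.} 6 (1978).

\bibitem{ELN} G.~A.~Elliott, C.~G.~Li, and Z.~Niu, Remarks on Villadsen algebras, arXiv:2209.10649.

\bibitem{EN-MD0} G.~A.~Elliott and Z.~Niu, The C*-algebra of a minimal homeomorphism of zero mean dimension, \emph{Duke Math. J.} 166 (2017).

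\bibitem{EN} G.~A.~Elliott and Z.~Niu, On the small boundary property, $\mathcal Z$-absorption, and Bauer simplexes, arXiv:2406.09748.

\bibitem{Fle} T.~Fleiner, A fixed-point approach to stable matchings and some applications, \emph{Math. Oper. Res.} 28 (2003).

\bibitem{GK} J.~Giol and D.~Kerr, Subshifts and perforation, \emph{J. Reine Angew. Math.} 639 (2010).

\bibitem{GL} E.~Glasner and C.~Liu, Comparison and almost finiteness for actions of amenable groups, arXiv:2609.23702.

\bibitem{Hay} R.~Haydon, A new proof that every Polish space is the extreme boundary of a simplex, \emph{Bull. London Math. Soc.} 7 (1975).

\bibitem{Kec} A.~S.~Kechris, \emph{Classical Descriptive Set Theory}, Springer, 1995.

\bibitem{Kerr} D.~Kerr, Dimension, comparison, and almost finiteness, \emph{J. Eur. Math. Soc.} 22 (2020).

\bibitem{KS} D.~Kerr and G.~Szab\'o, Almost finiteness and the small boundary property, \emph{Comm. Math. Phys.} 374 (2020).

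\bibitem{Kir} Z.~Kir\'aly, Better and simpler approximation algorithms for the stable marriage problem, \emph{Algorithmica} 60 (2011).

\bibitem{Lind} E.~Lindenstrauss, Mean dimension, small entropy factors and an embedding theorem, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 89 (1999).

\bibitem{LW} E.~Lindenstrauss and B.~Weiss, Mean topological dimension, \emph{Israel J. Math.} 115 (2000).

\bibitem{Nar22} P.~Naryshkin, Polynomial growth, comparison, and the small boundary property, \emph{Adv. Math.} 406 (2022).

\bibitem{Nar24} P.~Naryshkin, URP, comparison, mean dimension, and sharp shift embeddability, arXiv:2410.01757.

\bibitem{Niu-Z} Z.~Niu, $\mathcal Z$-stability of transformation group C*-algebras, \emph{Trans. Amer. Math. Soc.} 374 (2021).

\bibitem{Niu} Z.~Niu, Comparison radius and mean topological dimension: Rokhlin property, comparison of open sets, and subhomogeneous C*-algebras, \emph{J. Anal. Math.} 146 (2022).

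\bibitem{Niu-Zd} Z.~Niu, Comparison radius and mean topological dimension: $\Int^d$-actions, \emph{Canad. J. Math.} 76 (2024).

\bibitem{OAI} OpenAI, Radius of comparison equals half the mean dimension, preprint, September 2026, github.com/openai/math.

\bibitem{Pet} G.~Petridis, New proofs of Pl\"unnecke-type estimates for product sets in groups, \emph{Combinatorica} 32 (2012).

\bibitem{SW} M.~Shub and B.~Weiss, Can one always lower topological entropy?, \emph{Ergodic Theory Dynam. Systems} 11 (1991).

\bibitem{Vac} A.~Vaccaro, Stable rank one, tracial local homogeneity and uniform property $\Gamma$, arXiv:2604.24682.

\bibitem{Vil} J.~Villadsen, Simple C*-algebras with perforation, \emph{J. Funct. Anal.} 154 (1998).

\end{thebibliography}

\end{document}
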